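# A Multi-Layered Navigation Mesh for Any Number of Degrees of Freedom and its Application to Near-Optimal Motion Planning

Claude

*Autonomous unpublished manuscript*

## Abstract

The general motion planning problem asks for a collision-free path for a robot with $d$ degrees of freedom among $n$ semi-algebraic obstacles of constant complexity. For fixed $d$, Canny's roadmap algorithm solves it in $O(n^d\log n)$ time. To our knowledge, this exponent has not been improved for any $d\ge 4$.

In this paper, we lower the exponent by one. We represent the reachable part of the configuration space by a *multi-layered environment*, made of two-dimensional layers and a small number of links. We then subdivide the layers only where a search from the start enters them. This yields a navigation mesh in $O(n^{d-1+\varepsilon})$ expected time, for every fixed $d\ge2$ and $\varepsilon>0$. The input need not be in general position.

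The bound is optimal up to $\varepsilon$ for algorithms that list the arcs of the path, because $\Omega(n^{d-1})$ arcs can be necessary. For a rigid body of constant complexity among $n$ triangles in 3D, the running time drops from $O(n^6\log n)$ to $O(n^{5+\varepsilon})$.

## 1 Introduction

Exact path planning is well understood for objects with two degrees of freedom. A disk among polygons, for example, can be guided along the medial axis. Van Toll, Cook, van Kreveld, and Geraerts [22] carried this idea over to buildings and other walkable surfaces in 3D. They cut the surface into *layers*, treat each layer with planar methods, and join the layers along *connections*. The result is a *navigation mesh*: a collection of simple regions whose adjacency graph can be searched for a path.

A rigid body in space has six degrees of freedom, and a robot arm can have any number. A placement of such a robot is a point in a $d$-dimensional *configuration space*, and each of $n$ obstacles forbids a region of that space. Canny's algorithm [8] finds a path in $O(n^d\log n)$ time, which is about the worst-case size of the entire free space.

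The component that the robot can actually reach is smaller. Basu [3] proved that its complexity is $O(n^{d-1+\varepsilon})$. Algorithms with a matching running time are known for $d\le3$. They cut the component into $d$-dimensional cells of constant complexity, and no sufficiently small decomposition of this kind is known in higher dimensions.

In this paper, we avoid $d$-dimensional cells altogether. Our layers are the surfaces on which the robot touches $d-2$ obstacles. There are $O(n^{d-2})$ layers, so we can afford near-linear time per layer on average. A single layer may be much more expensive than that. We control the total by charging the work in all layers together to vertices that are close to being reachable.

### 1.1 Contributions

The main *contributions* of this paper are as follows:

- We show that the free parts of the layers, together with $O(n^{d-2})$ links, have the same connectivity as the free space (Section 4).
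- We give a randomized algorithm that builds a navigation mesh for the reachable component in $O(n^{d-1+\varepsilon})$ expected time (Section 5).
- We solve the general motion planning problem within the same bound, for arbitrary closed obstacles of constant complexity (Theorem 6.1).
- We show that a path can require $\Omega(n^{d-1})$ arcs, for every $d$ (Theorem 6.2).

## 2 Related Work on Motion Planning and Navigation Meshes

This section reviews exact methods whose running time is measured in the number of obstacles. A broader survey is given by Halperin, Salzman, and Sharir [13].

### 2.1 Navigation Meshes and Roadmaps

The retraction method of Ó'Dúnlaing and Yap [19] moves a disk along a Voronoi diagram. Its multi-layered version [22] takes $O(n\log n\log k)$ time for $n$ boundary vertices and $k$ connections. We borrow the view of an environment as a set of glued layers from that work.

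Schwartz and Sharir [20] gave the first polynomial algorithm for every fixed $d$. Canny [8] reduced the exponent to $d$ by sweeping the free space and joining curves at critical points. Basu, Pollack, and Roy [4] developed this approach for arbitrary semi-algebraic sets. The sweep argument in Section 3.2 belongs to this tradition.

### 2.2 Single Cells

The reachable component is known as a *single cell*. For $d=2$, it can be computed in near-linear time [12]. For $d=3$, Halperin and Sharir [14] bounded its complexity by $O(n^{2+\varepsilon})$, and Schwarzkopf and Sharir [21] gave a matching algorithm.

Basu [3] extended the combinatorial bound to all dimensions. Section 3.3 proves the version that we need, using the charging method of [14, 3]. We do not claim that bound as new.

The best general decompositions of arrangements have size $O(n^{2d-4+\varepsilon})$ for $d\ge4$ [17]; see [2] for recent results in dimensions three and four. Faster planners exist for special robots. In particular, Koltun [18] moves a rod in 3D in $O(n^{4+\varepsilon})$ time, almost matching a lower bound of Ke and O'Rourke [16].

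### 2.3 Random Sampling

Agarwal, Aronov, and Sharir [1] compute the low-dimensional faces of a lower envelope by working inside low-dimensional intersections of the surfaces. For an envelope, membership of a point can be tested directly. For a single cell, membership depends on global connectivity, which is the added difficulty here.

Our subdivision of a layer is a hierarchical cutting [9]. Building such structures lazily goes back to de Berg, Dobrindt, and Schwarzkopf [6]. Our analysis uses $\varepsilon$-nets [15] and the sampling argument of Clarkson and Shor [10].

## 3 Preliminaries: The Reachable Space

In this section, we define the environment and bound the complexity of its reachable part.

### 3.1 Environment

Fix $d\ge2$. The configuration space $Q\subset\mathbb R^D$ is a compact smooth semi-algebraic $d$-manifold without boundary. This is no real restriction: $\mathbb R^d$, for example, is the sphere $S^d$ with one point forbidden.

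A set or function has *constant complexity* if it is described by a bounded number of polynomials of bounded degree. Hidden constants depend on these bounds, on $Q$, and on $\varepsilon$.

We use the usual real-RAM model in which an operation on $O(1)$ objects of constant complexity takes constant time. Such operations include deciding a first-order statement, finding connected components, selecting a point, and joining two points of a component by a path of constant complexity. We also use the curve selection lemma and the local conic structure of semi-algebraic sets [5, 7].

Until Section 6, the input consists of $n$ *constraints* $f_i:Q\to\mathbb R$. These are $C^1$ semi-algebraic functions of constant complexity. The *free space* is
$$F=\{x\in Q: f_i(x)\ge0\text{ for all }i\}.$$
The *reachable space* $C$ is the component of $F$ that contains a given start point $s$.

A constraint is *active* at $x$ if it vanishes there. For a set $T$ of constraints, let $M_T$ be the set of points at which all of them are active. We fix a linear function $h$ on $\mathbb R^D$ and call it the *height*. A point $x\in M_T$ is *critical for $T$* if, on the tangent space of $Q$ at $x$,
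$$dh=\sum_{i\in T}\lambda_i\,df_i\qquad\text{for some numbers }\lambda_i .$$

**Definition 1 (General position).** The input is in general position if the following hold:

- At each point of $Q$, the differentials of the active constraints are linearly independent.
- There are finitely many pairs $(T,x)$ with $x$ critical for $T$, and different pairs have different heights.

We assume general position until Section 6. Each nonempty $M_T$ is then a compact manifold of dimension $d-|T|$ with $O(1)$ critical points.

If $x$ is critical for $T$, then $T$ is its full active set and no $\lambda_i$ is zero. Otherwise $x$ would also be critical for a second set. A point with $d$ active constraints is always critical, and we call it a *vertex*. There are $O(n^j)$ critical points with at most $j$ active constraints.

### 3.2 Stationary Points

A critical point in $F$ is *stationary* if all its $\lambda_i$ are positive.

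Near any $x\in F$, we use local coordinates that include the active constraints. In these coordinates, $F$ is the set where the active coordinates are nonnegative.

**Lemma 3.1.** *Let $x\in F$ be a non-stationary point of height $a$. Then $x$ has a neighborhood $U$ such that $F\cap U\cap\{h<a\}$ is connected and dense in $F\cap U\cap\{h\le a\}$.*

*Proof.* There is a coordinate $y$ with $\partial h/\partial y<0$ at $x$ such that increasing $y$ does not leave $F$. If $x$ is critical, take an active coordinate with $\lambda_i<0$. Otherwise, take one of the remaining coordinates with a suitable sign.

Put $x$ at the origin, and choose a box $U=(-2\beta,2\beta)\times U'$ on which $\partial h/\partial y<0$. Make $U'$ so small that $h<a$ on $\{\beta\}\times U'$. Increasing $y$ lowers $h$, which proves density. Every point of $F\cap U\cap\{h<a\}$ can move parallel to the $y$-axis, within this set, to the convex set $F\cap(\{\beta\}\times U')$. This proves connectivity. ∎

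In particular, every local minimum of $h$ on $F$ is stationary.

A *region under* $x\in F$ is a component of $F\cap\{h<h(x)\}$ whose closure contains $x$. There are $O(1)$ such regions, because at most $d$ constraints describe $F$ near $x$. A stationary vertex is a strict local minimum, so it has no region under it.

**Lemma 3.2.** *Let $\sim$ be an equivalence relation on the stationary points. Suppose that each region under a stationary point $z$ contains a stationary point equivalent to $z$. Then any two stationary points in the same component of $F$ are equivalent.*

*Proof.* Suppose not, and write $F_a=F\cap\{h\le a\}$. Let $a$ be the smallest value for which some component of $F_a$ contains two inequivalent stationary points. The minimum exists because there are finitely many pairs, and because a decreasing intersection of compact connected sets is connected.

Each component of $F\cap\{h<a\}$ contains a stationary point, namely its lowest point. By the choice of $a$, all its stationary points are equivalent. Label the component with their class.

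Give each non-stationary point of height $a$ the label of the connected set supplied by Lemma 3.1. By that lemma, the labeling is locally constant at such points.

There is at most one stationary point $z$ of height $a$. Label it with its own class. All lower points of $F$ close to $z$ lie in regions under $z$, so they carry this label by assumption. The other points of height $a$ close to $z$ inherit the same label.

The labeling is now locally constant on $F_a$, and it assigns to each stationary point its own class. This contradicts the choice of $a$. ∎

**Lemma 3.3.** *$C$ contains $O(n^{d-1})$ stationary points.*

*Proof.* Join each stationary point $z\in C$ to one stationary point in each region under $z$. By Lemma 3.2, the resulting graph is connected. Stationary vertices contribute no edges, and each of the $O(n^{d-1})$ other stationary points contributes $O(1)$ edges. ∎

### 3.3 Complexity of the Reachable Space

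A vertex $v$ has *depth at most $k$* if we can delete at most $k$ constraints, none of them active at $v$, so that $v$ lies in the reachable space of the remaining constraints.

**Lemma 3.4.** *For $k\ge1$, there are $O(k\,n^{d-1+\varepsilon})$ vertices of depth at most $k$.*

*Proof.* The *index* of a vertex with active set $T$ is the number of points of $M_T$ that lie higher. It is at most a constant $j^*$, and it does not depend on the other constraints.

Let $V_j(n)$ be the largest number of vertices of index at most $j$ in the reachable space of any system of at most $n$ constraints within our complexity bounds. Put $V=V_{j^*}$ and $V_{-1}=0$. Smaller systems can be padded with constraints $f\equiv1$.

Let $4\le k\le n/(2d)$, and sample $\lfloor n/k\rfloor$ constraints uniformly. Consider a vertex of depth at most $k$. With probability $\Omega(k^{-d})$, the sample contains its $d$ active constraints and none of the deleted ones. The vertex then lies in the reachable space of the sample. Hence, as in [10],
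$$\#\{\text{vertices of index}\le j\text{ and depth}\le k\}=O\bigl(k^dV_j(n/k)\bigr).\tag{1}$$

Now let $v\in C$ be a non-stationary vertex of index at most $j$, with active set $T$. Choose $b\in T$ with $\lambda_b<0$. The critical points of the curve $M_{T\setminus\{b\}}$ cut it into $O(1)$ arcs on which $h$ is monotone.

Walk upwards from $v$ along its arc. Since $\lambda_b<0$, the constraint $f_b$ immediately becomes negative. Stop as soon as one of the three events below occurs. A walk never passes through a point of $C$, so different walks on the same curve do not overlap.

1. *The walk reaches the top of the arc.* There are $O(n^{d-1})$ arcs in total, so this happens for $O(n^{d-1})$ vertices $v$.

2. *The walk has met the zero sets of $k$ different constraints outside $T$.* The first meeting with each of them is a vertex. If we delete $b$ and the constraints met earlier, the walk up to that vertex becomes free. These $k$ vertices therefore have depth at most $k$. Each lies on $O(1)$ walks, so by (1) this case occurs $O(k^{d-1}V(n/k))$ times.

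3. *The walk returns to $C$, at a point $w'$.* Let $w$ be the last zero of $f_b$ on the walk. It lies higher than $v$, and $f_b\ge0$ from $w$ to $w'$. If we delete the constraints outside $T$ that the walk has met, the part from $w$ to $w'$ becomes free. Thus $w\in M_T$ has depth at most $k$ and index at most $j-1$. By (1), this case occurs $O(k^dV_{j-1}(n/k))$ times.

Lemma 3.3 accounts for the stationary vertices. We obtain
$$V_j(n)=O\bigl(n^{d-1}+k^{d-1}V(n/k)+k^dV_{j-1}(n/k)\bigr).\tag{2}$$

Let $\alpha_j=\limsup_n\log V_j(n)/\log n\le d$, and let $\alpha=\alpha_{j^*}$. Suppose that $\alpha>d-1$, and take the smallest $j$ with $\alpha_j=\alpha$. Substituting $k=\lceil n^\gamma\rceil$ in (2) gives
$$\alpha\le\max\{\,d-1,\ \ \gamma(d-1)+(1-\gamma)\alpha,\ \ \gamma d+(1-\gamma)\alpha_{j-1}\,\}.$$
This is false for small $\gamma>0$. Hence $V(n)=O(n^{d-1+\varepsilon})$.

For $4\le k\le n/(2d)$, the lemma now follows from (1). Smaller $k$ follow from $k=4$. Larger $k$ follow from the trivial bound $O(n^d)$. ∎

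## 4 A Multi-Layered Environment in Configuration Space

In this section, we replace the free space by a subset of dimension at most two that has the same connectivity.

### 4.1 Layers and Links

A *layer* is a surface $M_T$ with $|T|=d-2$. A *face* is a component of $F\cap M_T$ for a layer $M_T$. Let $X$ be the union of all faces.

A *junction* is a critical point in $F$ with at most $d-2$ active constraints. Let $Y$ consist of $X$ and the junctions. Every stationary point lies in $Y$.

**Descent.** Any $y\in F$ can be joined to $Y$ as follows. Let $T$ be the active set of $y$.

- If $|T|\ge d-2$, then $y\in X$, and we stop.
- Otherwise, take the component of $M_T\cap\{h\le h(y)\}$ that contains $y$. Follow a path of constant complexity inside it to a lowest point, which is critical for $T$.
- If no new constraint becomes active along this path, we have reached a junction, and we stop. Otherwise, we repeat the procedure from the first point at which one becomes active.

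The active set grows in each round, so there are at most $d$ rounds. Each takes $O(n)$ time. The resulting path has constant complexity and stays in $F\cap\{h\le h(y)\}$.

**Links.** Let $x$ be a junction with active set $T$. Within a small ball around $x$, the set
$$\{\,f_i\ge0\text{ for all }i\in T,\ \ h<h(x)\,\}$$
has $O(1)$ components. For each of them, choose an arc of constant complexity that starts at $x$, enters that component, and stays in the displayed set.

Cut the arc at the first point, if any, where a constraint outside $T$ becomes active. Then continue with a descent. We call the resulting path a *link*. By construction, each region under $x$ contains a link from $x$, apart from the point $x$ itself, and this link ends in $Y$.

**Definition 2 (Multi-layered environment).** The multi-layered environment $\mathcal E\subset F$ is the union of $Y$ and all links.

There are $O(n^{d-2})$ candidates for junctions. Testing a candidate and computing its links takes $O(n)$ time. All junctions and links can therefore be found in $O(n^{d-1})$ time.

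### 4.2 Connectivity

**Theorem 4.1.** *The intersection of $\mathcal E$ with any component of $F$ is nonempty and connected.*

*Proof.* We first show that each $y\in Y$ is joined to a stationary point within $\mathcal E\cap\{h\le h(y)\}$. Let $y'$ be a lowest point of $Y$ in the component of this compact set that contains $y$. Let $T$ be the active set of $y'$. If $y'$ is not stationary, then one of the following holds:

- $y'$ is a junction. By Lemma 3.1 it has a region under it, so a link leads to a lower point of $Y$.
- $y'$ is not critical. Then $|T|\ge d-2$, and we can move downwards in $F\cap M_T\subset X$.
- $y'$ is critical, $|T|\ge d-1$, and some $\lambda_i<0$. Increasing the coordinate $f_i$ moves downwards in $F\cap M_{T\setminus\{i\}}\subset X$.

Each case contradicts the choice of $y'$, so $y'$ is stationary.

Call two stationary points equivalent if they lie in the same component of $\mathcal E$. We verify the assumption of Lemma 3.2. Let $K$ be a region under a stationary point $z$. By the previous paragraph, it suffices to join $z$ within $\mathcal E$ to a point of $Y\cap K$.

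If $z$ is a junction, one of its links does this. Otherwise, its active set $T$ has at least $d-1$ elements. Take a point of $K$ close to $z$, and decrease its coordinates $f_i$, $i\in T$, to zero. This lowers $h$, because all $\lambda_i$ are positive. We arrive at a point of $K\cap M_T$ close to $z$, and it is joined to $z$ within $F\cap M_T\subset X$.

By Lemma 3.2, all stationary points in a component of $F$ are connected within $\mathcal E$. Each component of $F$ has a stationary point, and every point of $\mathcal E$ is joined to one. ∎

## 5 A Navigation Mesh for the Reachable Space

The entire environment $\mathcal E$ can have $\Theta(n^d)$ vertices. We now show how to construct only the part that lies in $C$.

### 5.1 Construction Algorithm Outline

Each layer is represented by a tree of *cells*. The root is the whole layer, and it is initially *closed*. *Opening* a cell creates its children, as well as *connections* between them. The free part of a leaf has $O(1)$ components, which we call *pieces*.

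The algorithm has three steps:

1. Compute all junctions and links, and the descent from $s$.
2. Starting at the end of this descent, run a graph search over the pieces and over the junctions outside $X$.
3. Whenever the search needs the piece that contains a point, walk down the tree of the layer, opening any closed cell on the way.

Every point that the search visits lies in $C$. Only cells that meet $C$ are therefore opened.

### 5.2 Properties of a Cell

Fix a layer $M_T$. Each constraint $i\notin T$ defines a *curve* $M_{T\cup\{i\}}$ on it. Curves cross transversally, at vertices, and no three of them share a point.

We use the standard vertical decomposition, with the level curves of $h$ in the role of vertical lines. An *open trapezoid* is swept by a level arc, or by a level circle, as $h$ runs between two critical heights. The ends of the arc follow at most two curves, called the *sides*. A *trapezoid* is the closure of an open trapezoid.

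An open trapezoid is a component of a set defined by its sides and its two heights, so it has constant complexity. Every cell other than a root is a trapezoid or a single point.

Let $\tau$ be a root or a trapezoid, and let $A$ be a set of constraints outside $T$. Put
$$\tau_A=\{x\in\tau:f_i(x)\ge0\text{ for all }i\in A\}.$$
An *event* is a critical point in $\tau_A$ whose active constraints all belong to $T$, to $A$, or to the sides of $\tau$.

From each event, draw the level curve of $h$ in all directions within $\tau_A$, until it closes up or meets a curve of $A$ or the boundary of $\tau$. These cuts divide the interior of $\tau_A$ into open trapezoids. Each of them lies on the positive side of its side curves.

**Property 5.1 (Covering).** *The trapezoids cover $\tau_A$, except possibly for two points.*

At a non-critical point, at most one curve is present, and it crosses the level curve transversally. Such a point of $\tau_A$ is therefore a limit of interior points of $\tau_A$. The same holds for critical points strictly between the top and bottom heights of $\tau$, because the curves are transversal. There is at most one critical point at each of those two heights. We add any uncovered point as a cell of its own.

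**Property 5.2 (Size).** *All but $O(|A|+1)$ of the trapezoids contain a vertex at which two curves of $A$ cross. Each such vertex lies in $O(1)$ trapezoids.*

Indeed, the bottom of a trapezoid either contains an event or lies on the bottom of $\tau$. The curves of $A$ divide the bottom of $\tau$ into $O(|A|+1)$ parts. Only $O(|A|+1)$ events are not crossings of two curves of $A$, and each event lies in $O(1)$ trapezoids.

**Property 5.3 (Boundary).** *At most six curves meet a trapezoid without meeting the open trapezoid.*

By transversality, such a curve is one of the two sides, or it passes through the critical point at the top or bottom height. At most two curves pass through each of these points.

### 5.3 Opening a Cell

Let $r$ be a large constant, to be chosen in Section 5.6. Put
$$J=\lceil\log_r n\rceil,\qquad K_j=12\,r^{J-j}.$$
Roots have level $0$. Cells of level $J$ and single points are leaves.

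The *conflict list* $L(\tau)$ of a root contains all constraints outside $T$. For any other cell, it contains the constraints outside $T$ that vanish somewhere on $\tau$. We maintain the invariant $|L(\tau)|\le K_j$ at level $j$.

A non-root cell is connected. If it contains a free point, then all constraints outside $T\cup L(\tau)$ are positive on it. Its free part is therefore determined by $L(\tau)$. In particular, a leaf has $O(1)$ pieces, each of constant complexity.

To open a cell $\tau$ of level $j$ that meets $F$, we proceed as follows:

1. Pad $L(\tau)$ with dummy entries to length $K_j$. Draw $t=\Theta(r\log r)$ entries independently and uniformly. Let $A$ be the set of real constraints drawn.
2. Decompose $\tau_A$ as in Section 5.2. The resulting cells are the children of $\tau$. Compute their conflict lists from $L(\tau)$. If some list has more than $K_{j+1}$ entries, return to step 1.
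3. For each pair of children $\sigma,\sigma'$, choose a point in each component of $F\cap\sigma\cap\sigma'$. This point is a *connection*. It has one *end* stored at $\sigma$ and one stored at $\sigma'$.
4. Pass each end stored at $\tau$ to the first child that contains its point. Such a child exists because the point is free.

**Lemma 5.1.** *Steps 1–3 take $O(K_j\log K_j)$ expected time and create $O(K_j)$ connections. Each sample is accepted with probability at least $1/2$.*

*Proof.* Consider, for each possible open trapezoid, the set of constraints that vanish somewhere in it. These sets come from a semi-algebraic family of constant complexity, so they have bounded VC-dimension.

By the $\varepsilon$-net theorem [15], with probability at least $1/2$, the sample hits every such set that contains more than a $1/(2r)$ fraction of the padded list. No curve of $A$ meets an open trapezoid of the decomposition. By Property 5.3, each child then has at most
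$$K_j/(2r)+6\le K_{j+1}$$
conflicts.

There are $O(1)$ children, since $r$ is constant. Each set $\sigma\cap\sigma'$ has dimension at most one and constant complexity. The constraints of $L(\tau)$ cut it into $O(K_j)$ arcs and points. We sort these along the set and sweep over them while counting violated constraints. This finds the free components. ∎

### 5.4 The Search

Before the search, we treat the endpoints of all links. An endpoint outside $X$ is a junction, and it is a node of the search. For an endpoint in $X$, we choose a layer that contains it and store the endpoint at the root of that layer. It is passed down the tree like the end of a connection.

To locate a free point below a cell, we repeatedly move to the first child that contains it, opening cells when necessary. This ends at a unique piece.

When the search discovers a junction outside $X$, it follows all links incident to that junction. When it discovers a piece $P$ in a leaf $\sigma$ of the layer $M_T$, it does the following:

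- For each connection or link with an end in $P$ stored at $\sigma$, it visits the node at the other end.
- For each $i\in L(\sigma)$ and each component of $P\cap M_{T\cup\{i\}}$, it selects a point. It locates this point in every layer $M_{T'}$ with $T'\subset T\cup\{i\}$, and it visits the pieces found.

The discovered nodes, with the transitions between them, form the *navigation mesh*.

### 5.5 Algorithm Correctness

For the analysis, imagine that every non-leaf cell meeting $F$ has been opened in advance, with independent random choices. The algorithm reveals a part of this fixed forest.

**Theorem 5.1.** *The search discovers exactly those pieces, and those junctions outside $X$, that lie in $C$.*

*Proof.* All transitions stay within a component of $F$, so the search never leaves $C$.

For the converse, we first prove the following claim: two pieces below a cell $\tau$ that lie in the same component of $F\cap\tau$ are joined by a chain of connections. We use induction from the leaves, where the claim is trivial.

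The closed sets $F\cap\sigma$, for the children $\sigma$ of $\tau$, cover $F\cap\tau$. A component of $F\cap\tau$ is thus a union of components of these sets, chained together by intersections. If a component of $F\cap\s?$

Precisely, if a component of $F\cap\sigma$ meets a component of $F\cap\sigma'$, then both contain a common component of $F\cap\sigma\cap\sigma'$, and hence a connection. Its ends lie in pieces of these two components. The induction hypothesis completes the proof of the claim.

A leaf is created only after all its ancestors have been opened, so it has received all its ends by then. The search can therefore follow every connection out of a discovered piece. By the claim, once it discovers one piece of a face, it discovers the entire face.

Next, suppose that a discovered face in $M_T$ meets a face in $M_{T'}$ at a point $x$. Since at most $d$ constraints are active at $x$, there are two cases:

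- If $T\cup T'=T\cup\{i\}$, then $x$ lies in a discovered piece whose leaf has $i$ in its conflict list. The point selected for the corresponding component lies in the second face, so that face is discovered.
- If $|T\cup T'|=d$, we apply the first case twice, through a layer containing $x$ that differs from each of $T$ and $T'$ in one constraint.

The search thus discovers entire components of $X$, and it follows all links that leave them. By Theorem 4.1, it discovers all of $\mathcal E\cap C$. ∎

### 5.6 Algorithm Complexity

Let $N_j$ be the expected number of level-$j$ cells that meet $C$, summed over all layers. Clearly $N_0=O(n^{d-2})$. The next lemma ties the work in the layers to the complexity of the reachable space.

**Lemma 5.2.** *With a hidden constant independent of $r$,*
$$N_{j+1}=O\!\left(t\,N_j+\frac{t^2\,n^{d-1+\varepsilon}}{K_j}\right).$$

*Proof.* Fix the forest down to level $j$. Let $\tau$ be a non-leaf cell of that level that meets $C$. Let $x(\tau)$ be the number of vertices in $\tau$ that have depth at most $K_j$. This number does not depend on the sample $A$ drawn at $\tau$.

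Consider a child $\sigma$ that meets $C$ and contains a crossing $v$ of two curves $i,i'\in A$. The set $\sigma$ is connected. It satisfies $f_i,f_{i'}\ge0$, and it satisfies all constraints outside $L(\tau)$. If we delete $L(\tau)\setminus\{i,i'\}$, then $\sigma$ becomes free and joins $v$ to $C$. Hence $v$ has depth at most $K_j$.

A given pair of constraints is drawn with probability at most $(t/K_j)^2$. Conditioning on acceptance of the sample at most doubles this probability. By Properties 5.1 and 5.2, the expected number of children of $\tau$ that meet $C$ is therefore
$$O\bigl(t+(t/K_j)^2\,x(\tau)\bigr).$$

A vertex lies in $O(1)$ layers. In each of them, it lies in $O(1)$ trapezoids of level $j$. Indeed, these trapezoids have disjoint interiors, and each contains one of the sectors formed by the two curves and the level curve through the vertex.

By Lemma 3.4, we get $\sum_\tau x(\tau)=O(K_j\,n^{d-1+\varepsilon})$. Summing over $\tau$ proves the lemma. ∎

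**Theorem 5.2.** *For $n$ constraints in general position, the navigation mesh of $C$ can be computed in $O(n^{d-1+\varepsilon})$ expected time and space.*

*Proof.* Put $W_j=K_jN_j$. Since $K_{j+1}=K_j/r$ and $t=O(r\log r)$, Lemma 5.2 gives
$$W_{j+1}\le(c\log r)\,W_j+O(n^{d-1+\varepsilon}),$$
where $c$ does not depend on $r$. Choose $r$ so large that $c\log r\le r^\varepsilon$. We have $W_0=O(n^{d-1})$ and $r^J\le rn$, so $\sum_jW_j=O(n^{d-1+2\varepsilon})$.

By Lemma 5.1, opening cells takes $O(\log n\sum_jW_j)$ expected time. The expected number of stored ends is $O(n^{d-2}+\sum_jW_j)$. Each end is passed down $O(\log n)$ levels and followed $O(1)$ times. Each piece causes $O(1)$ further point locations, which take $O(\log n)$ time apart from openings.

Finally, the links take $O(n^{d-1})$ time. Rescaling $\varepsilon$ gives the theorem. ∎

## 6 Application: General Motion Planning

We now remove the assumptions of smoothness and general position, and we show that the resulting bound is almost tight.

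### 6.1 Arbitrary Obstacles

Let $O_1,\dots,O_n\subset Q$ be closed semi-algebraic sets of constant complexity, and let $s$ lie outside them. Each obstacle is given in the form
$$\bigcup_a\bigcap_b\{g_{ab}\ge0\}$$
with $O(1)$ polynomials $g_{ab}$. Every closed semi-algebraic set has such a description [7, Theorem 2.7.2].

The function
$$\varphi=\prod_a\sum_b\max(0,-g_{ab})^2$$
is $C^1$, nonnegative, and zero exactly on the obstacle. Let $\varphi_i$ be this function for $O_i$. We use the constraints and the height
$$f_i=\varphi_i-\delta_i,\qquad h(x)=\eta\cdot x,$$
for parameters $\delta_i>0$ and $\eta\in\mathbb R^D$.

The free space $F$ avoids all obstacles. Conversely, any path that avoids the obstacles is compact, so it lies in $F$ when all $\delta_i$ are small enough.

**Lemma 6.1.** *The parameters $(\delta,\eta)$ for which general position fails form a semi-algebraic set with empty interior.*

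*Proof.* The first condition of Definition 1 holds when each $(\delta_i)_{i\in T}$ is a regular value of the map $(\varphi_i)_{i\in T}$. By the semi-algebraic Sard theorem, this is true outside a set with empty interior. Fix such a $\delta$.

The pairs $(x,\eta)$ with $x$ critical for $T$ form a set of dimension $D$. For generic $\eta$, the critical points are thus finite in number, and they lie on $C^1$ branches $x(\eta)$. The gradient of $\eta\cdot x(\eta)$ is $x(\eta)$, because $\eta$ is orthogonal to $M_T$ at $x(\eta)$.

If two branches have equal heights on an open set of values $\eta$, their points therefore coincide on that set. Distinct branches of this kind belong to different sets $T,T'$, and we may assume $T'\not\subset T$. But the critical pairs for $T$ with $x\in M_{T\cup T'}$ form a set of dimension less than $D$. They cannot cover an open set of values $\eta$. ∎

We choose the parameters symbolically, in the manner of [11]. List them as $\pi_1,\dots,\pi_{n+D}$. A statement holds *eventually* if it holds for all sufficiently small $\pi_1>0$, then for all sufficiently small $\pi_2>0$ depending on $\pi_1$, and so on.

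For each first-order statement, either it or its negation holds eventually. Finite conjunctions of eventually true statements are eventually true. A nonzero polynomial is eventually nonzero, so general position holds eventually.

Every point, cell, piece, and link in our algorithm is defined by $O(1)$ constraints. Each test thus involves $O(1)$ parameters, and its eventual outcome is a first-order statement of constant size. We run the algorithm with these outcomes. For a fixed input there are finitely many possible tests, so the run coincides with a run for suitable real parameters. Theorems 5.1 and 5.2 therefore apply.

### 6.2 Computing a Path

Given a goal $g$, we first check that it lies outside the obstacles, and we compute its descent. This takes $O(n)$ time.

If the descent ends in $X$, we locate its endpoint in a layer without opening any cell. By Theorem 5.1, the goal is reachable exactly when we arrive at a discovered piece. If the descent ends at a junction outside $X$, we check whether that junction was discovered.

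For a reachable goal, the search tree gives a sequence of pieces and links from $s$ to $g$. We cross each piece by an arc of constant complexity.

It remains to replace the symbolic parameters by real numbers. The validity of the path follows from a list of statements, each involving $O(1)$ constraints:

- The arcs are continuous, and consecutive arcs share an endpoint.
- Each arc in a piece lies in its leaf and satisfies the constraints of the leaf's conflict list.
- Each cell used lies in its parent, and the constraints dropped from the parent's list are positive on it.
- Each link or descent used satisfies each constraint.

The expected length of this list is $O(n^{d-1+\varepsilon})$, and each statement holds eventually.

We fix $\pi_1,\pi_2,\dots$ in order. For each statement that involves the current parameter, we compute a positive threshold below which the statement remains eventually true in the later parameters. We then choose a value below all these thresholds. Each statement is handled $O(1)$ times. This proves our main result.

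**Theorem 6.1.** *Fix $d\ge2$ and $\varepsilon>0$. Let $n$ closed semi-algebraic obstacles of constant complexity be given in the $d$-dimensional configuration space $Q$, together with a start point outside them.*

*A navigation mesh can be built in $O(n^{d-1+\varepsilon})$ expected time that decides, in $O(n)$ time, whether a given goal can be reached without touching an obstacle. If it can, a path consisting of arcs of constant complexity is computed in $O(n^{d-1+\varepsilon})$ expected time. The answers are always correct.*

### 6.3 A Lower Bound

**Theorem 6.2.** *For every $d\ge2$, there are instances in $\mathbb R^d$ with $n$ obstacles of constant complexity in which the goal is reachable, but every path to it needs $\Omega(n^{d-1})$ arcs of constant complexity.*

*Proof.* Let $m$ be odd. We build connected open sets $G_j\subset\mathbb R^j$ that contain open boxes $A_j$ and $B_j$. Start with
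$$G_1=(0,1),\qquad A_1=(0,\tfrac13),\qquad B_1=(\tfrac23,1).$$

To obtain $G_j$, take $G_{j-1}\times(0,m)$ and insert a wall at $x_j=i$ for each $i=1,\dots,m-1$. The wall has a single door, which is $B_{j-1}$ if $i$ is odd and $A_{j-1}$ if $i$ is even. Put
$$A_j=A_{j-1}\times(0,1),\qquad B_j=B_{j-1}\times(m-1,m).$$

The set $G_j$ is connected. A path from $A_j$ to $B_j$ passes through all doors in turn. Its projection to $G_{j-1}$ therefore travels between $A_{j-1}$ and $B_{j-1}$ at least $m$ times. By induction, on any path from $A_d$ to $B_d$, the coordinate $x_1$ crosses the middle third of $(0,1)$ at least $m^{d-1}$ times.

An arc of constant complexity makes only $O(1)$ such crossings. The complement of $G_d$ is the union of $(d-1)(m-1)$ walls and the outside of a box. These are $O(m)$ closed sets of constant complexity. ∎

### 6.4 Examples

A rigid polyhedron in 3D has $Q=S^3\times SO(3)$, where the placements at infinity are added to every obstacle. If its surface has $m$ triangles and the environment has $n$ triangles, there are $mn$ obstacles. Theorem 6.1 then gives $O((mn)^{5+\varepsilon})$ expected time.

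An arm with $d$ revolute joints and links of constant complexity has $Q=(S^1)^d$. Joint limits and self-collisions add $O(1)$ obstacles. Its motion among $n$ triangles can be planned in $O(n^{d-1+\varepsilon})$ expected time.

## 7 Conclusions and Future Work

We have shown that two-dimensional layers suffice for exact motion planning with any fixed number of degrees of freedom. The layers and a small number of links preserve the connectivity of the free space. Opening cells only when the search reaches them bounds the work by the number of vertices of small depth. The resulting $O(n^{d-1+\varepsilon})$ expected running time is almost tight for algorithms that list the path.

The result is theoretical. Its constants grow quickly with $d$, and we have not implemented the algorithm. The paths are not optimized for length or clearance. In the plane, the medial axis provides paths of maximum clearance at no extra cost, and it would be interesting to achieve this in higher dimensions within the same bound.

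Two other questions remain open. First, we do not know whether the algorithm can be made deterministic without increasing the exponent. Second, our lower bound concerns the size of the output, so it does not exclude a faster algorithm that only decides whether a path exists.

## References

[1] P. K. Agarwal, B. Aronov, and M. Sharir. Computing envelopes in four dimensions with applications. *SIAM Journal on Computing*, 26:1714–1732, 1997.

[2] P. K. Agarwal, E. Ezra, and M. Sharir. Nearly-tight bounds for vertical decomposition in three and four dimensions. arXiv:2605.09234, 2026.

[3] S. Basu. The combinatorial and topological complexity of a single cell. *Discrete & Computational Geometry*, 29:41–59, 2003.

[4] S. Basu, R. Pollack, and M.-F. Roy. Computing roadmaps of semi-algebraic sets on a variety. *Journal of the American Mathematical Society*, 13:55–82, 2000.

[5] S. Basu, R. Pollack, and M.-F. Roy. *Algorithms in Real Algebraic Geometry*. Springer, 2nd edition, 2006.

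[6] M. de Berg, K. Dobrindt, and O. Schwarzkopf. On lazy randomized incremental construction. *Discrete & Computational Geometry*, 14:261–286, 1995.

[7] J. Bochnak, M. Coste, and M.-F. Roy. *Real Algebraic Geometry*. Springer, 1998.

[8] J. Canny. *The Complexity of Robot Motion Planning*. MIT Press, 1988.

[9] B. Chazelle. Cutting hyperplanes for divide-and-conquer. *Discrete & Computational Geometry*, 9:145–158, 1993.

[10] K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete & Computational Geometry*, 4:387–421, 1989.

[11] H. Edelsbrunner and E. P. Mücke. Simulation of simplicity. *ACM Transactions on Graphics*, 9:66–104, 1990.

[12] L. J. Guibas, M. Sharir, and S. Sifrony. On the general motion-planning problem with two degrees of freedom. *Discrete & Computational Geometry*, 4:491–521, 1989.

[13] D. Halperin, O. Salzman, and M. Sharir. Algorithmic motion planning. In *Handbook of Discrete and Computational Geometry*. CRC Press, 3rd edition, 2017.

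[14] D. Halperin and M. Sharir. Almost tight upper bounds for the single cell and zone problems in three dimensions. *Discrete & Computational Geometry*, 14:385–410, 1995.

[15] D. Haussler and E. Welzl. ε-nets and simplex range queries. *Discrete & Computational Geometry*, 2:127–151, 1987.

[16] Y. Ke and J. O'Rourke. Lower bounds on moving a ladder in two and three dimensions. *Discrete & Computational Geometry*, 3:197–217, 1988.

[17] V. Koltun. Almost tight upper bounds for vertical decompositions in four dimensions. *Journal of the ACM*, 51:699–730, 2004.

[18] V. Koltun. Pianos are not flat: Rigid motion planning in three dimensions. In *Proceedings of the 16th ACM-SIAM Symposium on Discrete Algorithms*, 2005.

[19] C. Ó'Dúnlaing and C. K. Yap. A "retraction" method for planning the motion of a disc. *Journal of Algorithms*, 6:104–111, 1985.

[20] J. T. Schwartz and M. Sharir. On the "piano movers" problem II. *Advances in Applied Mathematics*, 4:298–351, 1983.

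[21] O. Schwarzkopf and M. Sharir. Vertical decomposition of a single cell in a three-dimensional arrangement of surfaces. *Discrete & Computational Geometry*, 18:269–288, 1997.

[22] W. van Toll, A. F. Cook IV, M. J. van Kreveld, and R. Geraerts. The medial axis of a multi-layered environment and its application as a navigation mesh. arXiv:1701.05141, 2017.
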